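# Near-Linear Time Approximation Schemes for k-Means, k-Median and Facility Location in Planar and Minor-Free Graphs

Claude

*Autonomous unpublished manuscript*

**Abstract.** We give a randomized $(1+\varepsilon)$-approximation algorithm for $k$-means, $k$-median and non-uniform facility location in edge-weighted graphs that exclude a fixed minor. It opens at most $k$ centers. For polynomially bounded weights it runs in time $2^{\mathrm{poly}(1/\varepsilon)}\,n\log^{8}n$. To our knowledge, no scheme with running time $f(\varepsilon)\,n^{O(1)}$ was known for any of the three problems, even in planar graphs.

## 1. Introduction

Let $G=(V,E)$ be a connected $n$-vertex graph with edge lengths $\ell$ and shortest-path metric $d$. We are given demands $w(v)$, a nonempty set $F\subseteq V$ of candidate centers with opening costs $o(f)$, and an integer $k\ge1$. A *solution* is a nonempty set $S\subseteq F$ with $|S|\le k$. For a fixed integer $z\ge 1$, its cost is

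$$\mathrm{cost}(S)=\sum_{f\in S}o(f)+\sum_{v\in V}w(v)\,d(v,S)^z .$$

Without opening costs, $z=1$ is $k$-median and $z=2$ is $k$-means. The case $z=1$, $k=n$ is non-uniform facility location. Lengths are integers in $[1,N]$, and demands and opening costs are integers in $[0,N]$, where $N\ge n\ge2$.

**Theorem 1.** *Fix $h$ and $z$. There is a randomized algorithm that, given an instance on a $K_h$-minor-free graph and $\varepsilon\in(0,1)$, returns a solution that costs at most $(1+\varepsilon)\mathrm{OPT}$ with probability at least $1-1/N$. Its expected running time is*

$$2^{\mathrm{poly}(1/\varepsilon)}\cdot n\log^{8}N .$$

The polynomial has degree $O(hz)$. Time counts arithmetic operations on numbers of $O(\log N)+\mathrm{poly}(1/\varepsilon)$ bits.

### Previous results

Local search gives approximation schemes for $k$-means and $k$-median in low-dimensional spaces [CKM19, FRS19] and in minor-free graphs [CKM19]. In both settings the exponent of $n$ grows with $1/\varepsilon$.

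Cohen-Addad [C18] reduced the time in fixed-dimensional Euclidean space to $nk(\log n)^{f(\varepsilon)}$. Near-linear time followed [CFS21], and the dependence on $\varepsilon$ there is now almost tight [CKSS26]. The graph case did not follow. As noted in [CPP19a], the technique of [C18] "seems hard to lift to the general planar case". The best previous schemes we know of are these.

| Problem | Graphs | Time |
|---|---|---|
| $k$-median, $k$-means, uniform facility location | minor-free | $n^{\mathrm{poly}(1/\varepsilon)}$ [CKM19] |
| $k$-median, $k$-means | minor-free | $f(k,\varepsilon)\,n^{O(1)}$ [A+23, BP24] |
| $k$-median | planar | $\tilde O\big((k/\varepsilon)^{\mathrm{poly}(1/\varepsilon)}\,n\big)$ [BJKW21] |
| $k$-median with $(1+\varepsilon)k$ centers, uniform facility location | planar | $2^{\tilde O(\varepsilon^{-5})}n^{O(1)}$ [CPP19a] |
| non-uniform facility location | planar | $n^{2^{\tilde O(\varepsilon^{-2})}}$ [CPP19b] |
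| non-uniform facility location | minor-free | quasi-polynomial [CLPP23] |

Very recently, Le [L26] embedded minor-free metrics into treewidth $O(\log n/\varepsilon)$ with expected distortion $1+\varepsilon$, and derived approximation schemes for connectivity problems. That route does not give Theorem 1. A dynamic program exponential in this width takes time $n^{\Omega(1/\varepsilon)}$, the logarithm is unavoidable [CG04], and expected distortion does not control squared distances.

### What is new

Theorem 1 gives near-linear time for every problem in the table, in every proper minor-closed class, without extra centers. It also allows opening costs and a bound on the number of centers together.

The dependence on $\varepsilon$ has the right form, although our polynomial is large. With unit lengths and demands, $F=V$ and no opening costs, the optimum is $n-k$ exactly when there is a dominating set of size $k$. Taking $\varepsilon=1/n$ decides this. So under the randomized Exponential Time Hypothesis, no scheme runs in time $2^{o(\varepsilon^{-1/2})}n^{O(1)}$, even on planar graphs [C+15, Chapter 14].

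### Outline

We turn any solution of cost $U$ into one of cost $\mathrm{OPT}+O(\varepsilon)U$, and iterate. There are three main ingredients.

1. **Anchors (Section 5).** We select some of the current centers as anchors. Some near-optimal solution serves each anchor within $\mathrm{poly}(1/\varepsilon)$ times its distance to the nearest other anchor.
2. **Hub trees (Section 4).** We measure lengths relative to the distance from the anchors. The paths that matter then have length $\mathrm{poly}(1/\varepsilon)$, whatever their true scale. A tree of depth $\mathrm{poly}(1/\varepsilon)$ approximates each of them with probability close to 1. Allowing rare failures avoids the lower bound of [CG04].
3. **A fast low-treedepth decomposition (Section 3).** This builds the tree in near-linear time.

To repair the failures without exceeding $k$ centers, we adapt the exchange argument of [C18, CFS21].

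## 2. Preliminaries

From now on, $O(\cdot)$ and $\mathrm{poly}(\cdot)$ may depend on $h$ and $z$, and we assume $h\ge5$. A $K_h$-minor-free graph has $O(n)$ edges. We write $o(S)=\sum_{f\in S}o(f)$, and we use $(x+y)^z\le 2^{z-1}(x^z+y^z)$ without comment. We assume some demand is positive, since otherwise the problem is trivial.

An *elimination forest* of a graph is a rooted forest on its vertices in which every edge of the graph joins an ancestor to a descendant. Its *depth* is the largest number of vertices on a root-to-leaf path. Every node counts as its own ancestor. Every connected subgraph has a *top* vertex, which is an ancestor of all its vertices.

We use two published results.

**Fact A** ([KPR93]; see also [R99, FT03]). *There is $\beta=\beta(h)\ge1$ with the following property. Given a $K_h$-minor-free graph with positive edge lengths and $\Delta>0$, one can sample in time $O(n\log n)$ a partition of the vertices into connected parts such that:*

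- *any two vertices of a part are at distance at most $\Delta$ in the graph;*
- *each ball of radius $r$ meets more than one part with probability at most $\beta r/\Delta$.*

The algorithm consists of $O(1)$ rounds of cutting components into shortest-path annuli at a random offset.

**Fact B** ([DHK05], building on [D+04]). *There is $c_h$ such that, for every $p\ge2$, the vertices of every $K_h$-minor-free graph can be partitioned into $p$ possibly empty sets so that deleting any one set leaves treewidth at most $c_hp$.*

Fact B is used only in the analysis.

## 3. Low treedepth in near-linear time

**Theorem 2.** *Given an $n$-vertex $K_h$-minor-free graph $Q$ and $\delta\in(0,1/2]$, one can sample in time $\mathrm{poly}(1/\delta)\,n\log^2(2n)$ a set $Z\subseteq V(Q)$ and an elimination forest of $Q-Z$ of depth $O(\delta^{-2h})$, such that $\Pr[x\in Z]\le\delta$ for every vertex $x$.*

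The new point is the running time. Stage 1 builds a cop decomposition [An86, AGGNT19] in few rounds. Stages 2 and 3 use layering ideas from [Dv20, DS20]. We never compute the graph minor structure decomposition, for which almost-linear time was obtained only recently [HJ26].

*Proof.* Distances in this proof count edges. The set $Z$ will consist of all discarded vertices.

**Stage 1: pieces.** Initially all vertices are *active*. A vertex stops being active when it is discarded or placed in a *piece*. The *active graph* is the subgraph induced by the active vertices. There are two kinds of rounds.

- A *growth round* treats each component $C$ of the active graph as follows. Pick $u,v\in C$ independently and uniformly, and compute a breadth-first tree of $C$ from $u$. For each older piece adjacent to $C$, select one of its neighbors in $C$. The new piece $P$ is the union of the tree paths from $u$ to $v$ and to the selected vertices. Record $C_P=C$ and $\phi_P(x)=d_C(u,x)$ for $x\in C$.
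- A *cut round* applies Fact A to the active graph with $\Delta=R$. It discards each active vertex that has an active neighbor in another part.

Pieces created in the same round are not adjacent. Suppose $P'$ is older than $P$ and adjacent to $C_P$. Then

$$P'\text{ is adjacent to }P,\qquad\text{and}\qquad C_P\subseteq C_{P'}. \tag{1}$$

The first statement holds by construction. The second holds because $C_P$ is connected, is adjacent to $P'$, and was active when $P'$ was created.

Let $P'$ and $P''$ be two such pieces. By (1), $C_{P'}$ and $C_{P''}$ intersect, so the pieces come from different rounds. Say $P''$ is older. It is adjacent to $C_P\subseteq C_{P'}$, and hence to $P'$. Thus the older pieces adjacent to $C_P$ are pairwise adjacent. Together with $C_P$ they form a clique minor, so there are at most $h-2$ of them. In particular $P$ is a union of at most $h-1$ tree paths from $u$, and

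$$\phi_P\text{ takes each value at most }h-1\text{ times on }P. \tag{2}$$

Set

$$J=\lceil\log_{4/3}(4n/\delta)\rceil,\qquad R=\lceil4\beta J/\delta\rceil,\qquad p=20(2R+1),\qquad T=\lceil 400(c_hp+1)\rceil .$$

A *phase* consists of $T$ growth rounds followed by one cut round. We run $J$ phases and then discard all vertices that are still active.

*Claim. Let $C_0$ be an active component with $n_0$ vertices at the start of a phase. With probability at least $1/2$, every active component inside $C_0$ has at most $n_0/2$ vertices after the phase.*

Call a round *dense* if, at its start, some radius-$R$ ball of the active graph contains more than $n_0/2$ vertices of $C_0$. Once a round is not dense, no later round is. If the cut round is not dense, its parts inside $C_0$ have at most $n_0/2$ vertices, and the conclusion holds. By Markov's inequality, it therefore suffices to show that the expected number of dense growth rounds in the phase is at most $T/2$.

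Take a partition $Y_1,\dots,Y_p$ of $C_0$ from Fact B. For each $i$ there is a set $X_i$ of at most $20(c_hp+1)$ vertices such that every component of $C_0-Y_i-X_i$ has at most $n_0/20$ vertices. To find it, root a tree decomposition of $C_0-Y_i$. Repeatedly take a lowest bag whose subtree contains more than $n_0/20$ remaining vertices, add the bag to $X_i$, and remove the vertices of that subtree.

Choose $i$ uniformly, independently of the algorithm. Condition on the algorithm's history before a dense growth round, and consider the pair $u,v$ chosen in the component that contains the large ball.

- With probability at least $1/4$, both lie in the ball. The tree path from $u$ to $v$ then has at most $2R+1$ vertices.
- The probability that the path is this short and meets $Y_i$ is at most $1/20$.
- The probability that $u$ and $v$ lie in the same component of $C_0-Y_i-X_i$ is at most $1/10$.

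So the new piece meets $X_i$ with probability at least $1/4-1/20-1/10=1/10$. Pieces are disjoint, so at most $|X_i|$ of them meet $X_i$. The expected number of dense growth rounds is therefore at most $200(c_hp+1)\le T/2$. This proves the claim.

Fix a vertex $x$, and count the size of its active component as 0 once $x$ is inactive. Each phase multiplies the expected size by at most $3/4$. Thus $x$ is active after $J$ phases with probability at most $n(3/4)^J\le\delta/4$. It is discarded in a cut round with probability at most $J\beta/R\le\delta/4$.

**Stage 2: a shallow forest of pieces.** Let $\mathcal G_1$ be the adjacency graph of the pieces. In it, the older neighbors of each piece form a clique of size at most $h-2$.

For $j=1,\dots,h-2$, define levels as follows. Put $\lambda_j(P)=0$ if $P$ has no older neighbor in $\mathcal G_j$. Otherwise put $\lambda_j(P)=1+\lambda_j(P^*)$, where $P^*$ is its oldest neighbor in $\mathcal G_j$. Let $\mathcal G_{j+1}$ keep the edges of $\mathcal G_j$ whose ends have equal $\lambda_j$. Older neighbors still form cliques, and every piece that had an older neighbor loses at least one. So $\mathcal G_{h-1}$ has no edges.

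If $P'$ is an older neighbor of $P$ in $\mathcal G_j$, then

$$\lambda_j(P)-\lambda_j(P')\in\{0,1\}. \tag{3}$$

This is clear if $P'=P^*$. Otherwise $P^*$ is an older neighbor of $P'$, and (3) follows by induction on the creation time.

Let $m=\lceil4h/\delta\rceil$ and choose a uniform residue $s$ modulo $m$. Discard every piece with $\lambda_j(P)\equiv s$ for some $j$. Each vertex is lost with probability at most $\delta/4$.

Consider a path of surviving pieces in $\mathcal G_j$ that always moves to an older piece. By (3), it splits into fewer than $m$ stretches of constant $\lambda_j$. Each stretch is a path of the same kind in $\mathcal G_{j+1}$. Hence such a path in $\mathcal G_1$ has at most $D_0=m^{h-2}$ pieces.

Let the parent of a surviving piece be its youngest surviving older neighbor in $\mathcal G_1$, if there is one. By the clique property and induction, all its surviving older neighbors are ancestors. We obtain an elimination forest of the surviving pieces, of depth at most $D_0$. By (1), all descendants of $P$ lie in $C_P$.

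**Stage 3: a shallow forest of vertices.** Let $m'=\lceil4D_0/\delta\rceil$ and choose a uniform residue $s'$ modulo $m'$. Discard $x$ if $\phi_P(x)\equiv s'$ for some ancestor $P$ of the piece containing $x$. This has probability at most $\delta/4$, so the total probability of discarding $x$ is at most $\delta$.

Let $C$ be a component of $Q-Z$, and let $P$ be the top piece among those that meet $C$. On $C$, the function $\phi_P$ changes by at most one along each edge and avoids a residue class. So it takes fewer than $m'$ values, and (2) gives $|C\cap P|\le hm'$.

Place $C\cap P$ on a path at the top of the forest, and recurse on the components of $C-P$. Their top pieces are proper descendants of $P$. The resulting elimination forest has depth at most $hm'D_0=O(\delta^{-2h})$.

Stage 1 consists of $JT=O(J^2/\delta)$ linear-time growth rounds and $J$ calls to Fact A. Stages 2 and 3 take time $O(D_0n)$. ∎

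## 4. Hub trees

A *hub tree* on a subset of $V$ is a rooted tree whose leaves are the vertices of that subset. Write $V_x$ for the set of leaves below a node $x$. Some internal nodes are *hubs*. A hub $x$ has a location $p_x\in V$ and values $g_x(v)\in[d(v,p_x),\infty]$ for $v\in V_x$. Define

$$\hat d(u,v)=\min\{g_x(u)+g_x(v): x\text{ is a hub and }u,v\in V_x\},\qquad \hat d(v,S)=\min_{f\in S}\hat d(v,f),$$

where an empty minimum is $\infty$. Then $\hat d\ge d$.

Let $R_x$ consist of the values of $g_x$ together with $\infty$. The *width* of the tree is the maximum, over leaves $v$, of the product of $|R_x|$ over the hubs $x$ above $v$.

### 4.1 A varying scale

Let $G'$ be a subgraph of $G$, and let $\rho:V(G')\to(0,\infty)$ satisfy $|\rho(u)-\rho(v)|\le d(u,v)$. The *relative length* of an edge $uv$ is

$$\min\left\{1,\ \frac{\ell(uv)}{\max(\rho(u),\rho(v))}\right\}.$$

The relative length of a path is the sum over its edges. Partitions whose scale varies in this way are familiar from Lipschitz extension [LN05]. Ordering small clusters in place of vertices follows [BP24].

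**Lemma 3.** *Given $G'$, $\rho$ and an integer $\Lambda\ge2$, one can sample in time $\mathrm{poly}(\Lambda)\,|V(G')|\log^2n$ a hub tree on $V(G')$, of linear size and depth $\mathrm{poly}(\Lambda)$, with the following properties.*

*(a) Every finite value of $g_x$ lies in $[\rho(p_x)/(4\Lambda),\ 2^{\Lambda+1}\rho(p_x)]$.*

*(b) Let $P$ be a fixed $u$–$v$ path in $G'$ of relative length at most $\Lambda$ and of length $L\le2^\Lambda\min_{y\in P}\rho(y)$. With probability at least $1-1/\Lambda$,*

$$\hat d(u,v)\le L+(L+\rho(u))/\Lambda .$$

*Proof.* To keep numbers short, round the relative lengths up to multiples of $1/n$. This adds at most 1 to any path. Apply Fact A to these lengths with $\Delta=\eta:=1/(8\Lambda)$, and call the parts *clusters*. In each cluster $X$, let $p_X$ maximize $\rho$.

Each $y\in X$ is joined to $p_X$ by a path of relative length at most $\eta<1$. If its true length is $t$, then $\rho\le\rho(p_X)+t$ along it, so $t/(\rho(p_X)+t)\le\eta$. Hence

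$$d(y,p_X)\le2\eta\rho(p_X)\qquad\text{and}\qquad\rho(y)\le\rho(p_X)\le2\rho(y). \tag{4}$$

Contracting the clusters gives a $K_h$-minor-free graph $Q$. Put $t_0=1+32\beta\Lambda^3$, and apply Theorem 2 to $Q$ with $\delta=1/(2\Lambda t_0)$.

The nodes of the elimination forest become hubs, with $X$ located at $p_X$. Attach each vertex as a leaf of its cluster. Attach the roots of the forest, and the vertices of discarded clusters, to a new root that is not a hub. For $v\in V_X$, put

$$g_X(v)=d_{G'[V_X]}(v,X)+2\eta\rho(p_X)$$

if the first term is at most $2^\Lambda\rho(p_X)$, and put $g_X(v)=\infty$ otherwise. By (4) this is a hub tree, and (a) holds. Each vertex lies in $\mathrm{poly}(\Lambda)$ sets $V_X$, so Dijkstra's algorithm computes all values within the stated time.

We prove (b). The expected number of edges of $P$ that join different clusters is at most $\beta(\Lambda+1)/\eta\le16\beta\Lambda^2$. So with probability at least $1-1/(2\Lambda)$, the path meets at most $t_0$ clusters. Given this, with probability at least $1-1/(2\Lambda)$ none of them is discarded.

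These clusters then form a connected subgraph of $Q-Z$. Let $X$ be its top vertex. Then $P$ lies in $V_X$ and contains some $y\in X$. Since $L\le2^\Lambda\rho(y)\le 2^\Lambda\rho(p_X)$, both $g_X(u)$ and $g_X(v)$ are finite. By (4), their sum is at most

$$L+4\eta\rho(p_X)\le L+8\eta\rho(y)\le L+(\rho(u)+L)/\Lambda .\qquad∎$$

### 4.2 The scale defined by a set of anchors

Let $B\subseteq V$ be a nonempty set of *anchors*, and let $K\ge2$ be an integer. For each vertex $v$, fix a nearest anchor $b(v)$ and put $a(v)=d(v,B)$. For $b\in B$, put $r_b=d(b,B\setminus\{b\})$, or $r_b=N^2$ if $|B|=1$. Finally, put

$$\pi(v)=\min_{b\in B}\big(d(v,b)+Kr_b\big).$$

The function $\pi$ is 1-Lipschitz. If a set $S$ satisfies $d(b,S)\le Kr_b$ for every anchor, then $\pi(v)$ is an upper bound on $d(v,S)$.

All these quantities are computable in time $O(n\log n)$ by multi-source shortest paths. In particular, when $|B|\ge2$, the value $r_b$ is the minimum of $a(u)+\ell(uv)+a(v)$ over edges $uv$ with $b(u)=b\ne b(v)$.

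**Lemma 4.** *In time $\mathrm{poly}(K)\,n\log^2n$ one can sample a hub tree on $V$ of size $O(n)$, depth $\mathrm{poly}(K)$ and width $2^{\mathrm{poly}(K)}\log N$, such that $\hat d(b,b)=0$ for all $b\in B$, and every fixed ordered pair $(u,v)$ satisfies*

$$\min\{\hat d(u,v),\pi(u)\}\le d(u,v)+\frac{d(u,v)+a(u)}K \tag{5}$$

*with probability at least $1-1/K$.*

*Proof.* **Construction.** Put $\kappa=20K$ and $\Lambda=\kappa^4$. Choose $\tau$ uniformly from $\{1,\dots,2K\}$, and put $s_b=r_b\kappa^{-\tau}$. The *core* of $b$ is $C_b=\{y:d(y,b)\le s_b\}$. Every vertex of $C_b$ has $b$ as its unique nearest anchor, so the cores are disjoint. Use Lemma 3 to sample:

- an *outer tree* for $G$, with $\rho(y)=\min_b(d(y,b)+s_b)$;
- for each anchor $b$ with $C_b\neq\{b\}$, an *inner tree* for $G[C_b\setminus\{b\}]$, with scale function $d(\cdot,b)$.

Delete from the outer tree all non-anchor leaves that lie in cores, and all nodes left with no vertex below them. Replace each leaf $b\in B$ by a new hub $x_b$ located at $b$. Its children are the leaf $b$ and the root of the inner tree, if there is one. Put $g_{x_b}(y)=d(y,b)$. For every hub $x$ strictly above $x_b$ and every $y\in C_b$, let $g_x(y)$ be the old value $g_x(b)$ plus $s_b$. The result is a hub tree on $V$.

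For the old value we have $s_b=\rho(b)\le\rho(p_x)+g_x(b)$. So the finite values of each outer hub still lie in $[\rho(p_x)/(4\Lambda),\,2^{\Lambda+3}\rho(p_x)]$.

Round every positive finite value up to $\lceil\log_2\kappa\rceil+1$ significant bits. This multiplies it by at most $1+1/\kappa$. Each outer or inner hub now has $O(\kappa\Lambda)$ distinct values, and each $x_b$ has $O(\kappa\log N)$. Every leaf lies below at most one $x_b$, so the width bound follows. Also $\hat d(b,b)=0$.

**Accuracy.** Fix $(u,v)$. Put $L=d(u,v)$, $b=b(u)$ and $M=L+a(u)$. At most one value of $\tau$ gives $M/\kappa<s_b<M$, so this event has probability at most $1/(2K)$. Fix any other value of $\tau$. We show that before rounding, with probability at least $1-1/\Lambda$,

$$\min\{\hat d(u,v),\pi(u)\}\le L+9M/\kappa. \tag{6}$$

This suffices, because $(1+1/\kappa)(L+9M/\kappa)\le L+M/K$ and $1/(2K)+1/\Lambda\le1/K$.

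*Case 1: $M\le s_b$.* A shortest $u$–$v$ path lies in $C_b$. If it passes within $M/\kappa$ of $b$, the hub $x_b$ gives $\hat d(u,v)\le L+2M/\kappa$. Otherwise the path avoids $b$, and the inner scale exceeds $M/\kappa\ge L/\kappa$ along it. Its relative length is then at most $\kappa$, and Lemma 3(b) gives $\hat d(u,v)\le L+M/\Lambda$ with the required probability.

*Case 2: $s_b\le M/\kappa$.* Suppose a core $C_{b'}$ contains $u$ or $v$. Then $s_{b'}\le2M/\kappa$. This is clear for $b'=b$, and for $b'\ne b$ it follows from

$$\kappa s_{b'}\le r_{b'}\le d(b',b)\le s_{b'}+M.$$

Let $u^*$ be the anchor whose core contains $u$, or $u$ itself if there is none. Define $v^*$ in the same way. Let $P$ be a shortest $u^*$–$v^*$ path, of length $L^*$. Then

$$L^*\le L+4M/\kappa,\qquad\rho(u^*)\le a(u)+3M/\kappa,\qquad L^*+\rho(u^*)\le2M .$$

If some $y\in P$ has $\pi(y)\le M/\kappa$, then $\pi(u)\le L+7M/\kappa$, and (6) holds. So assume that $\pi>M/\kappa$ on $P$. We check the hypotheses of Lemma 3(b) for $P$ in the outer tree.

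Put $\sigma=M/(5K\kappa)$, so that $L^*\le\kappa^2\sigma/2$. Call $y\in P$ *low* if $\rho(y)\le\sigma$. For each low $y$, fix an anchor $b_y$ attaining $\rho(y)$, and call it the *owner* of $y$. We have

$$5K\sigma<\pi(y)\le\sigma+Kr_{b_y},$$

and hence $r_{b_y}\ge4\sigma$. This has two consequences.

- We have $\rho\ge\sigma\kappa^{-2K}$ on all of $P$. So $L^*\le2^\Lambda\min_P\rho$.
- Low vertices with different owners are at least $2\sigma$ apart. So there are at most $L^*/(2\sigma)+1\le\kappa^2/2$ owners.

Now we bound the relative length of $P$. An edge $e$ that has length at least $\sigma$, or has an end that is not low, has relative length at most $\ell(e)/\sigma$. These edges contribute at most $\kappa^2/2$.

Every other edge has two low ends with the same owner. Group these edges by owner and by the integer $j\ge0$ for which the larger value of $\rho$ at the two ends lies in $(2^{-j-1}\sigma,2^{-j}\sigma]$. At most $2K\log_2\kappa+1\le\kappa^2/4$ values of $j$ occur. All ends of the edges in one group are within $2^{-j}\sigma$ of the owner. Since $P$ is a shortest path, the group has total length at most $2^{1-j}\sigma$, and hence relative length at most 4.

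The relative length of $P$ is therefore at most $\kappa^2/2+\kappa^4/2\le\Lambda$. By Lemma 3(b), with probability at least $1-1/\Lambda$ the outer tree gives the pair $(u^*,v^*)$ an estimate of at most $L^*+2M/\Lambda$. In the combined tree, the same hub gives $(u,v)$ an estimate larger by at most $4M/\kappa$. This proves (6). ∎

### 4.3 Optimizing over a hub tree

**Lemma 5.** *Consider a hub tree on $V$ of size $O(n)$, depth $D$ and width $W$. Let $\varphi_v:[0,\infty]\to\{0,\dots,Y\}\cup\{\infty\}$, with $Y\ge N$, be functions that can be evaluated at one argument each in total time $O(n)$. Put*

$$\Phi(S)=o(S)+\sum_v\varphi_v(\hat d(v,S)).$$

*In time $O\big(nW^3(D\log n\log Y/\varepsilon)^2\big)$ one can minimize $\Phi$ over the sets $S\subseteq F$ with $|S|\le k$ to within a factor $1+\varepsilon$, or find that the minimum is infinite.*

*Proof.* Insert non-hub nodes so that every node has at most two children. The tree still has size $O(n)$, and its height is $H=O(D\log n)$.

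A *profile* at a node $t$ is an element of $\prod_xR_x$, where $x$ ranges over the hubs strictly above $t$. There are at most $W$ profiles. The profile *of* a set $S\subseteq F\cap V_t$ is $(\min_{f\in S}g_x(f))_x$. For an arbitrary profile $\xi$, put

$$\Phi_t(S,\xi)=o(S)+\sum_{v\in V_t}\varphi_v\Big(\min_{\text{hubs }x\text{ above }v}\big(g_x(v)+\mu_x\big)\Big).$$

Here $\mu_x=\xi_x$ if $x$ is strictly above $t$, and $\mu_x=\min_{f\in S\cap V_x}g_x(f)$ otherwise. At the root, $\Phi_t=\Phi$.

At an internal node $t$ with children $t_i$,

$$\Phi_t(S,\xi)=\sum_i\Phi_{t_i}(S\cap V_{t_i},\xi').$$

If $t$ is not a hub, then $\xi'=\xi$. Otherwise $\xi'$ is $\xi$ extended by $\mu_t$. Both $\mu_t$ and the profile of $S$ are read off from the coordinatewise minimum of the profiles of the sets $S\cap V_{t_i}$.

Put $\gamma=\varepsilon/(2H+2)$. We round costs up to $\lceil\log_2(1/\gamma)\rceil+1$ significant bits, which leaves $O(\gamma^{-1}\log Y)$ possible finite values. The table at $t$ is indexed by triples $(\xi,\zeta,y)$ of two profiles and a rounded cost. An entry stores, by pointers, a set $S$ of profile $\zeta$ with $\Phi_t(S,\xi)\le y$.

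At a leaf, try the at most two possible sets for every $\xi$. At an internal node, try all combinations of child entries that are consistent with the recurrence, add their costs and round up. For each triple, keep a set of least cardinality among those generated.

Let $t$ have height $j$, and let $\Phi_t(S,\xi)$ be finite. By induction on $j$, the table has an entry with this $\xi$, with the profile of $S$, with cardinality at most $|S|$, and with $y\le(1+\gamma)^{j+1}\Phi_t(S,\xi)$. At the root, return an entry of least $y$ among those of cardinality at most $k$. The loss is at most $(1+\gamma)^{H+1}\le1+\varepsilon$.

Each internal node takes time $O(W^3\gamma^{-2}\log^2Y)$, and the leaves take time $O(nWD)$ in total. ∎

## 5. Choosing the anchors

From now on, $\varepsilon$ is sufficiently small in terms of $z$, the number $1/\varepsilon$ is an integer, and

$$K=\varepsilon^{-z-1}.$$

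The first lemma makes room for extra centers. It is a variant of the deletion lemmas in [CKM19, CFS21].

Let $S$ and $B$ be solutions, and map each $f\in S$ to a nearest point $b(f)\in B$. Let $B_0$ be the set of points of $B$ with no preimage. For $b\in B\setminus B_0$, let $\mathrm{mate}(b)$ be a preimage closest to $b$.

**Lemma 6.** *There is a set $S'\subseteq S$ that contains all mates and satisfies:*

1. *$k-|S'|\ge\lfloor\varepsilon(k-|B|+|B_0|)\rfloor$;*
2. *$d(v,S')\le3d(v,S)+2d(v,B)$ for all $v\in V$;*
3. *$\mathrm{cost}(S')\le\mathrm{cost}(S)+O(\varepsilon)(\mathrm{cost}(S)+\mathrm{cost}(B))$.*

*Proof.* The set $S$ has $e=|S|-|B|+|B_0|$ centers that are not mates. Delete $\lfloor\varepsilon e\rfloor$ of them uniformly at random. Item 1 holds because

$$k-|S'|=\lfloor k-|S|+\varepsilon e\rfloor\ge\lfloor\varepsilon(k-|S|+e)\rfloor.$$

Let $f\in S$ be nearest to $v$. Then

$$d(f,\mathrm{mate}(b(f)))\le2d(f,B)\le2d(v,S)+2d(v,B),$$

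which gives item 2. The center $f$ is deleted with probability at most $\varepsilon$. So item 3 holds in expectation, and hence for some choice. ∎

**Lemma 7.** *Given a solution $A$ of cost $U>0$, one can compute in expected time $O(n\log^4N)$ a solution $B\subseteq A$ of cost $O(U)$ with the following property. There is a solution $S_0$ such that*

$$\mathrm{cost}(S_0)\le\mathrm{OPT}+O(\varepsilon)U\qquad\text{and}\qquad d(b,S_0)\le Kr_b/12\quad\text{for all }b\in B.$$

*Proof.* Assign each vertex to a nearest center of $A$, and let $\omega_f$ be the total demand assigned to $f$. Remove from $A$ the centers with $\omega_f=0$. The cost is still at most $U$.

For each $q=1,2,4,\dots,2^{\lceil\log_2n\rceil}$, run the following greedy procedure, in the style of [MP03]. Let $\theta_f$ be the least power of two, possibly fractional, with

$$\omega_f\theta_f^z\ge U/q+o(f).$$

Scan $A$ in nondecreasing order of $\theta_f$, breaking ties uniformly at random. Accept $f$ if its distance from every center accepted so far exceeds $\theta_f$. Let $A_q$ be the accepted set. Then

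$$d(f,f')>\max(\theta_f,\theta_{f'})\qquad\text{for distinct }f,f'\in A_q, \tag{7}$$

$$\omega_f\,d(f,A_q)^z\le2^z(U/q+o(f))\qquad\text{for }f\in A\setminus A_q. \tag{8}$$

By (8) and $o(A)\le U$, deleting from $A$ at most $q$ centers of $A\setminus A_q$ leaves a solution of cost $O(U)$.

Take the least $q$ with $|A\setminus A_q|\le q$, and put $B=A_q$. Such a $q$ exists because the largest value qualifies. We have $\mathrm{cost}(B)=O(U)$.

**Existence of $S_0$.** Suppose $q>1$. By minimality, we can delete $q/2$ centers of $A\setminus A_{q/2}$ from $A$. This gives a solution $A'$ of cost $O(U)$ with $|A'|\le k-q/2$. Apply Lemma 6 with an optimal solution in the role of $S$ and $A'$ in the role of $B$. We obtain a solution $S'$ with

$$k-|S'|\ge\lfloor\varepsilon q/2\rfloor,\qquad\mathrm{cost}(S')\le\mathrm{OPT}+O(\varepsilon)U .$$

If $q=1$, an optimal solution already has these two properties, and we call it $S'$.

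Call $b\in B$ *far* if $d(b,S')>Kr_b/12$. If $|B|=1$, no anchor is far, since all distances are less than $N^2$. Otherwise (7) gives $r_b>\theta_b$, and so

$$\frac K{12}\sum_{b\text{ far}}\Big(\frac Uq+o(b)\Big)\le\sum_{f\in A}\omega_f\,d(f,S')^z\le\sum_vw(v)\big(d(v,A)+d(v,S')\big)^z=O(U).$$

The far anchors therefore have total opening cost $O(U/K)$. Their number is $O(q/K)=O(\varepsilon^2q)$, which is at most $\varepsilon q/2$ for small $\varepsilon$. Being an integer, it is at most $\lfloor\varepsilon q/2\rfloor$. Let $S_0$ be $S'$ together with the far anchors.

**Running time.** We argue as in [EHS20]. In each run, label every vertex with its distance to the accepted set. When a center is accepted, run Dijkstra's algorithm from it, expanding only vertices whose label strictly decreases.

Fix a vertex $v$ and one of the $O(\log N)$ values of $\theta$. Among the centers with this value that could still be accepted, let $j$ count those whose distance to $v$ is less than the label of $v$. The number $j$ never increases. Given that an acceptance changes the label of $v$, the accepted center is uniform among these $j$ centers, so $j$ at least halves in expectation.

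The label therefore changes $O(\log n)$ times in expectation for each value of $\theta$. Each of the $O(\log n)$ runs takes expected time $O(n\log^3N)$. ∎

## 6. The algorithm

**Proposition 8.** *There is a constant $c=c(z)$ with the following property. Given a solution $A$ of cost $U$, one can compute in expected time $2^{\mathrm{poly}(1/\varepsilon)}n\log^7N$ a solution that always costs at most $U$, and that costs at most $\mathrm{OPT}+c\varepsilon U$ with probability at least $1/2$.*

*Proof.* If $U=0$, return $A$. Otherwise compute $B$ by Lemma 7, and then sample a hub tree for $B$ by Lemma 4.

**A surrogate cost.** Call an anchor $b$ *tight* if $\pi(b)=Kr_b$. Call a set $S\subseteq F$ *certified* if $\hat d(b,S)\le Kr_b$ for every tight anchor $b$. Put

$$t_v(S)=\big\lfloor\min\{\hat d(v,S),\pi(v)\}\big\rfloor,$$

$$\psi_v(S)=\min\{t_v(S),\,a(v)/\varepsilon\}^z+\Big(\big(a(v)+t_{b(v)}(S)\big)^z-\big(a(v)/\varepsilon\big)^z\Big)_+,$$

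where $(y)_+=\max(y,0)$. Thus a vertex uses its own distance estimate only up to $a(v)/\varepsilon$, and any excess is estimated at its anchor. This limits the damage when its own estimate fails.

Define $\Phi(S)=o(S)+\sum_vw(v)\psi_v(S)$ if $S$ is certified, and $\Phi(S)=\infty$ otherwise.

The first term of $\psi_v$ depends only on $\hat d(v,S)$, and the second only on $\hat d(b(v),S)$. Each certification condition also involves a single vertex. So $\Phi$ has the form required by Lemma 5, with $Y=(KN)^{O(1)}$. Run that algorithm and return the cheaper of its output and $A$. If it finds no set of finite value, return $A$.

Since $W=2^{\mathrm{poly}(K)}\log N$ and $D=\mathrm{poly}(K)$, the running time is as stated. The cost guarantee follows from the next two claims and $\mathrm{OPT}\le U$.

**Claim 1.** *Every certified set $S$ is nonempty and satisfies $\mathrm{cost}(S)\le\Phi(S)$.*

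Fix $v$, and let $b$ attain the minimum in $\pi(v)$. Then

$$d(v,b)+Kr_b=\pi(v)\le d(v,b)+\pi(b).$$

Since $\pi(b)\le Kr_b$ always holds, $b$ is tight. Hence $S$ is nonempty and $d(v,S)\le d(v,b)+Kr_b=\pi(v)$. Distances are integers and $\hat d\ge d$, so $d(v,S)\le t_v(S)$ for every $v$.

It follows that $x=d(v,S)$ is at most both $t_v(S)$ and $a(v)+t_{b(v)}(S)$. The identity $x^z=\min(x,p)^z+(x^z-p^z)_+$, with $p=a(v)/\varepsilon$, now gives $x^z\le\psi_v(S)$. This proves Claim 1.

**Claim 2.** *With probability at least $1/2$, some solution $S$ has $\Phi(S)\le\mathrm{OPT}+O(\varepsilon)U$.*

Take $S_0$ from Lemma 7, and apply Lemma 6 to $S_0$ and $B$. This defines $B_0$, the mates, and a solution $S_1$ containing all mates, with

$$k-|S_1|\ge\lfloor\varepsilon|B_0|\rfloor,\qquad\mathrm{cost}(S_1)\le\mathrm{OPT}+O(\varepsilon)U,\qquad d(b,S_1)\le Kr_b/4\quad(b\in B).$$

For each vertex $v$, fix a nearest center $f(v)\in S_1$. None of these choices depends on the hub tree.

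Call a pair *good* if it satisfies (5). Call an anchor $b$ *bad* if at least one of the pairs $(b,f(b))$ and $(b,\,b(f(b)))$ is not good. Each anchor is bad with probability at most $2/K$. Define

$$S=\big(S_1\setminus\{\mathrm{mate}(b):b\in B\setminus B_0\text{ is bad}\}\big)\ \cup\ \{b\in B:b\text{ is bad}\}.$$

A center $f\in S_1$ can be missing from $S$ only if $b(f)$ is bad, and in that case $b(f)\in S$.

*Cardinality.* Only the bad anchors in $B_0$ increase the number of centers. By Markov's inequality, with probability at least $1-2/(\varepsilon K)\ge3/4$ there are at most $\varepsilon|B_0|$ of them, and hence at most $\lfloor\varepsilon|B_0|\rfloor$. In that case $|S|\le k$.

*Certification.* For every outcome and every anchor $b$,

$$\min\{\hat d(b,S),\pi(b)\}\le3\,d(b,S_1)<Kr_b. \tag{9}$$

Indeed, if $b$ is bad, then $b\in S$ and $\hat d(b,S)=0$. Otherwise $S$ contains $f(b)$ or $b(f(b))$. Both lie within $2d(b,S_1)$ of $b$, and both form a good pair with $b$. Since $a(b)=0$, inequality (5) gives (9).

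For a tight anchor, (9) forces $\hat d(b,S)<Kr_b$. So $S$ is always certified.

*Cost.* Fix $v$, and write $x=d(v,S_1)$, $a=a(v)$ and $b=b(v)$. Then $d(b,S_1)\le x+a$. By (9), for every outcome,

$$\psi_v(S)\le(a/\varepsilon)^z+(3x+4a)^z=O(\varepsilon^{-z})(x^z+a^z). \tag{10}$$

Call $v$ *typical* if the pairs $(v,f(v))$ and $(b,f(b))$ are good and both $f(v)$ and $f(b)$ lie in $S$. This fails with probability at most $6/K=6\varepsilon^{z+1}$.

Suppose $v$ is typical, and put $y=x+(x+a)/K$. By (5), $t_v(S)\le y$ and $t_b(S)\le(1+1/K)(x+a)=y+a$. Hence

$$\psi_v(S)\le\min(y,a/\varepsilon)^z+\big((y+2a)^z-(a/\varepsilon)^z\big)_+ .$$

If $y+2a\le a/\varepsilon$, the right side equals $y^z$. Otherwise it is at most $(y+2a)^z$, and $a<\varepsilon(y+2a)$ gives $y+2a\le y/(1-2\varepsilon)$. In both cases

$$\psi_v(S)\le x^z+O(\varepsilon)(x^z+a^z). \tag{11}$$

Combining (10) and (11),

$$\mathbb E\big[(\psi_v(S)-x^z)_+\big]=O(\varepsilon)(x^z+a^z).$$

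The expected opening cost of the bad anchors is at most $2o(B)/K$. Summing over all vertices with weights $w(v)$ gives

$$\mathbb E\big[(\Phi(S)-\mathrm{cost}(S_1))_+\big]=O(\varepsilon)\big(\mathrm{cost}(S_1)+\mathrm{cost}(B)\big)=O(\varepsilon)U .$$

By Markov's inequality, $\Phi(S)\le\mathrm{OPT}+O(\varepsilon)U$ with probability at least $3/4$. A union bound with the cardinality event proves Claim 2, and with it the proposition. ∎

**Proof of Theorem 1.** Let $\varepsilon_0\in(0,1)$ be the requested accuracy. Choose an admissible $\varepsilon=\Theta(\varepsilon_0)$ with $\alpha:=c\varepsilon\le\varepsilon_0/3$. Start with any single candidate center. Its cost $U_0$ is at most $N^{O(1)}$. Apply Proposition 8 repeatedly.

The cost never increases. After $j$ successful calls it is at most

$$\frac{\mathrm{OPT}}{1-\alpha}+\alpha^jU_0 .$$

For some $j=O(\log N)$, this is at most $(1+2\alpha)\mathrm{OPT}+\alpha$. Costs are integers, so the cost is then 0 if $\mathrm{OPT}=0$, and at most $(1+\varepsilon_0)\mathrm{OPT}$ otherwise.

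Each call succeeds with probability at least $1/2$, conditioned on the earlier calls. By a Chernoff bound, $O(\log N)$ calls contain $j$ successes with probability at least $1-1/N$. The total expected time is $2^{\mathrm{poly}(1/\varepsilon_0)}\,n\log^8N$. ∎
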